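\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{qu}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ax}{Ax}

\title[First-order theory of 3-manifold groups]{Decidability of first-order theory in Seifert and orientable 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aschenbrenner, Friedl and Wilton asked whether $3$-manifold groups have decidable first-order theory. Gray and Levine showed that Nil and Sol manifolds give negative answers. They conjectured that the Diophantine problem is decidable for every Seifert manifold whose base orbifold has negative Euler characteristic. We prove that the entire first-order theory of these groups, with constants, is decidable. So the Nil manifolds are the only Seifert manifolds for which either problem is undecidable. We then prove that the group of a compact orientable $3$-manifold has decidable first-order theory if and only if no prime summand is a Nil or Sol manifold.
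\end{abstract}

\maketitle

\section{Introduction}

The classical decision problems of group theory have positive solutions for fundamental groups of compact $3$-manifolds. The survey \cite{AFW} describes these solutions and ends with open problems, including the following.

\begin{qu}[{\cite[Questions 5.2 and 5.3]{AFW}}]
Does every $3$-manifold group have decidable Diophantine problem? Does it have decidable first-order theory?
\end{qu}

Gray and Levine \cite{GL} answered both parts negatively and began a classification. Let $G$ be the group of a Seifert manifold with base orbifold $B$. For $\chi(B)\geq0$ they showed that each problem is decidable exactly when $G$ is virtually abelian. For $\chi(B)<0$ they showed that a subgroup of index at most $2$ has decidable Diophantine problem, and conjectured that $G$ itself does. Their theorem leaves the first-order theory in this case open. Our first result completes the classification for both problems. First-order theories of groups always include constants.

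\begin{thmA}
Let $M$ be a compact Seifert fibered $3$-manifold, possibly non-orientable and possibly with boundary. Let $B$ be its base orbifold and $G=\pi_1(M)$.
\begin{enumerate}
\item If $\chi(B)<0$, then $G$ has decidable first-order theory.
\item In general, the first-order theory of $G$ is decidable if and only if its Diophantine problem is decidable, and this holds if and only if $M$ is not a closed Nil manifold.
\end{enumerate}
\end{thmA}

The method also passes through the prime and torus decompositions.

\begin{thmB}
Let $M$ be a compact orientable $3$-manifold. Then $\pi_1(M)$ has decidable first-order theory if and only if no prime summand of $M$ is a closed Nil or Sol manifold.
\end{thmB}

\begin{corC}
Every knot or link group has decidable first-order theory. Every Seifert $3$-manifold group has decidable single equation problem.
\end{corC}

The second assertion was also conjectured in \cite{GL}. It follows from Theorem~A together with \cite[Theorem B]{GL}, which covers $\chi(B)\ge 0$.

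We now relate these results to earlier work. Equations and inequations are decidable in hyperbolic groups \cite{DG}, in toral relatively hyperbolic groups \cite{Da}, and in groups that are virtually direct products of hyperbolic groups \cite{CHR}. Liang \cite{Li} solved equations in central extensions of hyperbolic groups. Much less is known about arbitrary sentences. The theories of free and torsion-free hyperbolic groups were analysed by Sela \cite{Se} and by Kharlampovich and Myasnikov, who proved them decidable \cite{KM1,KM2}. This deals with closed hyperbolic $3$-manifolds, but it does not pass formally to finite or central extensions. For example, decidability for the Baumslag--Solitar groups $BS(k,k)$, which are Seifert groups, is obtained only conditionally in the recent paper \cite{KM3}. Theorem~A removes the condition.

Both theorems come from a reduction theorem for acylindrical actions, Theorem~\ref{reduction}. Its proof does not use the solutions of the Tarski problems. We place the group inside a nonstandard model of a recursively enumerable theory, and show that subgroups with a connected orbit in an asymptotic cone are elementary. Decidability then follows from the completeness theorem.

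Several ideas are borrowed. Shortening by automorphisms is due to Rips and Sela \cite{RS}, and Dahmani and Guirardel \cite{DG} used Rips' theory to solve equations. Our substitution of generic paths is in the spirit of Merzlyakov \cite{Me} and of Sela's test sequences. Bounded cocycles also enter Liang's argument. Nonstandard free groups are studied by Miasnikov and Nikolaev \cite{MN}.

\section{Preliminaries}

\subsection{Notation}
Bold letters denote finite tuples, and the length of a tuple is the largest length of an entry. The stabiliser of a point $y$ in a group $Q$ is $Q_y$. An \emph{arc} is a compact segment that is not a point. Manifolds are connected.

\subsection{First-order theory of groups}
We use standard facts on ultrapowers and saturation from \cite{CK}. Structures are many-sorted, with finite language.

\begin{dfn}
A \emph{coding} of a group $G$ over a structure $\fR$ consists of a finite disjoint union $S$ of $\emptyset$-definable sets of $\fR$ and a map from $S$ onto a symmetric generating set of $G$. We require that from $n$ one can compute a formula $W_n$ of $\fR$ defining
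\[
\{(s_1,\dots,s_n)\in S^n: s_1\cdots s_n=_G1\}.
\]
The structure $\fR[G]$ is $\fR$ together with a new sort for the group $G$ and the map $S\to G$.
\end{dfn}

We also write $S$ for its image. In our applications every element of $S$ is effectively definable. Decidability of the theory of $\fR[G]$ then gives decidability of the theory of $G$ with constants.

\subsection{Acylindrical actions}
Let $N=\langle h\rangle$ be a normal subgroup of $G$ that is trivial or infinite cyclic. Let $S\supseteq N$ be a symmetric generating set, possibly infinite. Let $X$ be the Cayley graph of $\Gamma=G/N$ with respect to $S$. Put $|g|=d(1,gN)$, and write $\tau$ for stable translation length.

The action on $X$ is \emph{acylindrical} if for every $r$ there are $R$ and $m$ such that, for any two vertices at distance at least $R$, at most $m$ elements of $\Gamma$ move both by at most $r$. Suppose this holds and $X$ is hyperbolic. Then each loxodromic element $c$ lies in a unique maximal virtually cyclic subgroup $E(c)$. Its \emph{axis} $\Ax(c)$ is a quasigeodesic with uniform constants joining its fixed points at infinity. The action is \emph{non-elementary} if there are loxodromic $a,b$ with $E(a)\ne E(b)$.

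\begin{dfn}
The triple $(G,N,S)$ is \emph{admissible} if the following hold for some constant $C$.
\begin{itemize}
\item[(A1)] $X$ is hyperbolic, and the action of $\Gamma$ is acylindrical and non-elementary.
\item[(A2)] For each $g\in\Gamma\setminus\{1\}$ of finite order there is a set $Z_g$ with $d(x,Z_g)\le C\,d(x,gx)$ for all vertices $x$. Here $Z_g$ is a vertex, or an axis $\Ax(c)$ with $\tau(c)\le C$.
\item[(A3)] Some section $\sigma\colon\Gamma\to G$ has $\sigma(g)\sigma(g')\sigma(gg')^{-1}\in\{h^i:|i|\le C\}$ for all $g,g'$.
\end{itemize}
\end{dfn}

\begin{lem}\label{facts}
For an admissible triple, after increasing $C$, the following hold for all loxodromic $c,c'$.
\begin{enumerate}
\item $|d(x,cx)-\tau(c)-2d(x,\Ax(c))|\le C$ for all $x$.
\item If $\Ax(c)$ and $\Ax(c')$ both pass within $r$ of two points at distance more than $C(r+\tau(c)+\tau(c'))$, then $E(c)=E(c')$.
\item The conclusion of \textup{(A2)} holds for every non-loxodromic $g\neq1$.
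\item The preimage of $E(c)$ in $G$ has a normal subgroup $\langle z\rangle$ with $[z,h]=1$ and $0<\tau(z)\le C\tau(c)$.
\item Let $\mu(c)$ be the least positive value of $\tau$ on $E(c)$. For every $n\ge1$ there is a loxodromic $c_n$ with $n\le\mu(c_n)\le\tau(c_n)\le Cn$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) are standard consequences of acylindricity. So are the facts that non-loxodromic elements have bounded orbits, that positive values of $\tau$ are bounded away from $0$, and that finite subgroups of the groups $E(c)$ have bounded order; see \cite{BF,Bo,Os2}.

For (3), let $g$ have infinite order, and take a vertex $p$ whose $\langle g\rangle$-orbit has uniformly bounded diameter. By hyperbolicity there is a constant $r$, independent of $m$, such that $1,g,\dots,g^m$ move all points of $[p,x]$ by at most $r$, except in a final segment of length $d(x,gx)+O(m)$. Acylindricity bounds the length of the rest, so $Z_g=\{p\}$ works.

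In (4) the preimage has a normal free abelian subgroup of bounded index and rank at most $2$. Averaging over the finite quotient gives an invariant rational complement to the direction of $h$, with bounded denominators.

For (5), take loxodromic $a,b$ with $E(a)\ne E(b)$, and let $k$ be large. The axis of $a^kb^k$ follows that of $a$ for a length proportional to $k$, and $E(a^kb^k)\ne E(a)$. By (2), $\mu(a^kb^k)$ grows linearly in $k$.
\end{proof}

\subsection{Actions on real trees}
An action on an $\R$-tree is \emph{mixing} if every arc is covered by finitely many translates of any other arc. It is \emph{axial} if the tree is a line with dense orbits. An action of $\Sigma$ on $Y$ has \emph{surface type} if $\Sigma$ is the group of a compact hyperbolic $2$-orbifold with conical singularities and $Y$ is dual to an arational measured foliation. Such actions have the following standard properties.
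\begin{itemize}
\item[(S1)] The action is mixing. If $Y$ is the minimal subtree of $\Sigma$ in a graph of actions of a larger group, then $Y$ lies in one vertex tree \cite[Lemma 1.18 and Proposition 1.25]{Gu}.
\item[(S2)] The non-trivial point stabilisers are the conjugates of the boundary and cone subgroups. The group $\Sigma$ does not split freely relative to them. A finitely generated non-elliptic subgroup of infinite index does split freely relative to its point stabilisers.
\item[(S3)] For $y\in Y$ there are automorphisms $\alpha_n$ of $\Sigma$, each restricting to a conjugation on every point stabiliser, with $d(y,\alpha_n(g)y)\to0$ for all $g\in\Sigma$. See \cite[Section 5]{RS}, and \cite[Section 4]{RW} for orbifolds.
\end{itemize}

We need three further results. The first is a special case of the Rips--Sela--Guirardel structure theorem.

\begin{theorem}[{\cite[Theorem 5.1]{Gu}}]\label{rips}
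Let a finitely generated group act minimally and non-trivially on an $\R$-tree with trivial arc stabilisers. Suppose it does not split over the trivial group relative to some finite family of elliptic subgroups. Then the tree is a graph of actions whose non-degenerate vertex actions are axial or of surface type.
\end{theorem}

\begin{theorem}[{\cite[Theorem 5.3]{Ho}}]\label{horbez}
Let $Q=Q_1*\dots*Q_p*F_r$ be countable, with $F_r$ free of finite rank. Suppose $Q$ acts minimally and non-trivially on an $\R$-tree $Y$, with dense orbits, trivial arc stabilisers and each $Q_i$ elliptic. Then there are minimal simplicial metric $Q$-trees $R_n$, with trivial edge stabilisers and each $Q_i$ elliptic, which have equivariant $1$-Lipschitz maps to $Y$ and whose translation length functions converge to that of $Y$.
\end{theorem}

\begin{theorem}[{Imanishi; see \cite[Theorem 3.1]{GLP} and \cite[Proposition 1.25]{Gu}}]\label{imanishi}
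Consider a finite symmetric set of isometries between arcs of a finite disjoint union of compact intervals. Put two intervals in the same class if they are linked by a chain of these isometries, each with non-degenerate domain. After a finite subdivision, each class is of one of two kinds.
\begin{enumerate}
\item \emph{Finite:} the isometries map whole intervals onto whole intervals, and every composite from an interval to itself is the identity.
\item \emph{Minimal:} each interval is covered by finitely many images, under composites, of subarcs of any given arc in the class.
\end{enumerate}
\end{theorem}

\subsection{Seifert 3-manifold groups}
We follow \cite{Sc}, so the base orbifold $B$ may have reflector curves. If $\chi(B)<0$, a regular fibre generates an infinite cyclic normal subgroup of $\pi_1(M)$. The quotient $\pi_1^{orb}(B)$ is then a non-elementary convex cocompact group of isometries of $\mathbb H^2$. If $\chi(B)\ge0$, then $\pi_1(M)$ is virtually abelian unless $M$ is a closed Nil manifold.

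\section{A reduction theorem for acylindrical actions}

This section proves the following result.

\begin{theorem}\label{reduction}
Let $(G,N,S)$ be admissible, where $S$ comes from a coding of $G$ over $\fR$. If the theory of $\fR$ is decidable, then so is the theory of $\fR[G]$.
\end{theorem}

\subsection{Nonstandard models and convex subgroups}
Expand $\fR[G]$ by the ordered field $\R$ with a predicate for $\Z$. Add symbols for $\Gamma$, $N$, $h$, $\sigma$, $|\cdot|$, $\tau$, $\mu$, the map $(g,n)\mapsto g^n$, the subgroups $E(c)$ and the parametrised axes. Let $\mathsf T$ consist of the following sentences, all true in this expansion:
\begin{enumerate}
\item[(i)] the theory of $\fR$, and the statements that each $W_n$ defines the relations of length $n$;
\item[(ii)] the least number principle for all formulas with parameters;
\item[(iii)] finitely many further sentences with explicit constants. These state that $X$ is geodesic and hyperbolic, that (A3) and Lemma~\ref{facts} hold, and that the new symbols obey the elementary laws used below, such as $\tau(g^n)=|n|\tau(g)$.
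\end{enumerate}
The expansion has undecidable theory, but $\mathsf T$ is recursively enumerable, and that is all we need.

Let $\fM$ be an $\aleph_1$-saturated model of $\mathsf T$. Write $\fR^*,G^*,N^*,S^*$ for the interpretations in $\fM$. Every element of $G^*$ centralises or inverts $N^*$. The elements of standard length form the subgroup $G_0$ generated by $S^*$.

A \emph{scale} is an infinite positive integer $s$ of $\fM$. Write $a\ll s$ if $a/s$ is infinitesimal. Define
\[
H=\{g\in G^*:|g|/s\text{ is finite}\},\qquad \|g\|=\operatorname{st}(|g|/s),\qquad K=\{g\in H:\|g\|=0\}.
\]
The metric $\|x^{-1}y\|$ makes $T=H/K$ geodesic and $0$-hyperbolic. So $T$ is an $\R$-tree on which $H$ acts transitively, and $K\supseteq S^*$ is the stabiliser of the base point $o$. The subgroup $N^*$ acts trivially, and a bar denotes the quotient by $N^*$.

A \emph{periodic line} is the image in $T$ of an axis $\Ax(c)$ with $\tau(c)\ll s$, when this image is non-empty. It is a bi-Lipschitz line in a tree, hence a geodesic line. An arc is \emph{periodic} if it lies in a periodic line.

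\begin{lem}\label{cone}
\begin{enumerate}
\item Distinct periodic lines share at most one point.
\item If $g\in H\setminus N^*$ fixes an arc, then its fixed set lies in one periodic line.
\item The stabiliser $E$ of a periodic line through $o$ is $D\rtimes E_o$. Here $D$ is a $\mathbb Q$-vector space that centralises $N^*$ and acts simply transitively on the line by translations, and $E_o$ acts on $D$ by $\pm1$.
\item There are uncountably many $H$-orbits of periodic lines.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{facts}(2), lines sharing an arc have the same group $E(c)$. This proves (1), and shows that the stabiliser of the line is the preimage of $E(c)$ in $H$. Part (2) follows from Lemma~\ref{facts}(1) and (3).

For (3), take $z$ from Lemma~\ref{facts}(4), so $\tau(z)\ll s$. If $n\tau(z)/s$ is finite, then $z^n$ translates the line by its standard part. By saturation, every real translation is obtained from some $n$ divisible by all standard positive integers. Such powers of $z$ form a $\mathbb Q$-vector space mapping onto $\R$. Let $D$ be the image of a linear section. Conjugation by $E$ sends $z$ to $z^{\pm1}$, so $D$ is normal in $E$.

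For (4), the number $\mu(c)$ depends only on the orbit of the line. By Lemma~\ref{facts}(5) and saturation, there is $c$ with $\tau(c)\ll s$ and $\mu(c)$ outside any given countable set. A conjugate of $c$ has an axis passing near $1$.
\end{proof}

\begin{dfn}
A subgroup $U$ is \emph{convex} at scale $s$ if $K\le U\le H$ and $Uo$ is connected. The translates of the subtree $Uo$ then partition $T$. A \emph{$U$-arc} is an arc lying in one of them.
\end{dfn}

We shall prove that $\fR^*[U]$ is an elementary substructure of $\fR^*[G^*]$ for every convex $U$. To do so we move witnesses from $H$ into $U$ in two steps. The first uses automorphisms and deals with lines and surfaces. The second uses approximation and deals with everything else.

\subsection{Adjoining lines and surfaces}
A \emph{surface tree} is a subtree of $T$ that contains no periodic arc and on which some subgroup of $\bar H$ has an action of surface type.

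\begin{lem}\label{surface}
The stabiliser in $\bar H$ of a surface tree $Y$ acts on $Y$ with surface type, and distinct translates of $Y$ share at most one point.
\end{lem}

\begin{proof}
Let $\Sigma\le \bar H$ act on $Y$ with surface type. Suppose a larger subgroup $Q$ acts with surface type on its minimal subtree. By (S2) the index $[Q:\Sigma]$ is finite, so that subtree is $Y$. The index is at most $42|\chi(\Sigma)|$. We may therefore assume that $\Sigma$ is maximal among such groups. It suffices to show that $g\in\Sigma$ whenever $g\in \bar H$ and $Y\cap gY$ contains an arc $J$.

Put $Q=\langle\Sigma,g\rangle$. Its minimal subtree is $QY$. This has no periodic arc, so its arc stabilisers are trivial. Take the Grushko decomposition of $Q$ relative to the point stabilisers of $\Sigma$. By (S2), $\Sigma$ lies in one factor $Q_1$.

Suppose $g\notin Q_1$. Then $\Sigma$ and $g\Sigma g^{-1}$ generate their free product. Apply mixing to three disjoint subarcs of $J$. In each of the two groups this gives a finite set of non-trivial elements such that every germ of an arc in $J$ is sent into $J$ by at least two of them. Alternating between the sets, we get $2^n$ distinct products of length $n$ sending a fixed germ into $J$. The images are distinct, since arc stabilisers are trivial. However, on $J\subset\R$ each factor is the restriction of one of finitely many isometries of $\R$, and these generate a group of polynomial growth. This is a contradiction.

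Hence $Q=Q_1$, and Theorem~\ref{rips} applies. By (S1), $Y$ lies in a vertex tree $Y'$. Since $Y'\cap gY'\supseteq J$, the whole of $Q$ preserves $Y'$. As $Y$ is not a line, this action has surface type. Maximality gives $Q=\Sigma$.
\end{proof}

\begin{lem}\label{shrink}
Let $U$ be convex, and let $Y\ni o$ be a periodic line or surface tree containing no $U$-arc. Then $V=\langle U,\{x\in H:xo\in Y\}\rangle$ is convex. Every finite tuple of $V$ lies in $\langle U,\mathbf u\rangle$ for some tuple $\mathbf u$ of $V$ with the following property: there are automorphisms $\beta_n$ of $V$, fixing $U$ pointwise, with $\|\beta_n(\mathbf u)\|\to0$.
\end{lem}

\begin{proof}
Each generator $x$ has $[o,xo]\subseteq Vo$, so $V$ is convex. Let $E$ be the stabiliser of $Y$ in $H$. Choose representatives $y$ for the $E$-orbits in $Y$, including $o$. Choose $t_y\in H$ with $t_yo=y$ and $t_o=1$.

We claim that $V$ is the fundamental group of the graph of groups with two vertex groups $U$ and $E$, and for each $y$ an edge identifying $E_y$ with $t_y^{-1}E_yt_y\le K$. That group maps onto $V$. A reduced loop has the form
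\[
u_0\,(t_{y_1}^{-1}g_1t_{y_1'})\,u_1\cdots(t_{y_m}^{-1}g_mt_{y_m'})\,u_m\qquad(u_i\in U,\ g_i\in E).
\]
It traces a path in $T$ consisting of $m$ segments in translates of $Y$, separated by $U$-arcs or points. Being reduced means that these segments are non-degenerate, and that two of them separated by a point lie in different translates. By Lemmas~\ref{cone}(1) and~\ref{surface} the path is geodesic. So the loop is non-trivial in $V$ when $m\ge1$, proving the claim.

If $Y$ is a line, then $V=U*_{E_o}(D\rtimes E_o)$. Take $\mathbf u$ in $D$ and let $\beta_n$ multiply $D$ by $1/n$.

Let $Y$ be a surface tree and $\Sigma=\bar E$. Replacing $Y$ by some $t_y^{-1}Y$ does not change $V$, so assume $\Sigma_o=1$. We first work in $\bar V$. Let $\mathbf v$ consist of generators of $\Sigma$, the finitely many $t_y$ with $\Sigma_y\ne1$, and any other $t_y$ needed for the given tuple. Take $\alpha_n$ from (S3) at the point $o$. Extend it to an automorphism of $\bar V$ fixing $\bar U$ and the $t_y$ outside $\mathbf v$. For $t_y$ in $\mathbf v$ with $y\ne o$, set $\alpha_n(t_y)=g_{n,y}t_y$, where $g_{n,y}\in\Sigma$ is chosen as follows.
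\begin{itemize}
\item If $\Sigma_y=1$, use density of orbits to arrange $g_{n,y}y\to o$.
\item If $\Sigma_y=\langle w\rangle\ne1$, require $\alpha_n(w)=g_{n,y}wg_{n,y}^{-1}$. This element fixes only the point $g_{n,y}y$ of $Y$, so $d(o,g_{n,y}y)=\frac12\|\alpha_n(w)\|\to0$.
\end{itemize}
Thus $\|\alpha_n(\mathbf v)\|\to0$.

The group $\bar V$ has a presentation over $\bar U$ with finitely many relators, involving only $\mathbf v$ and elements of $\bar K$. Lift these coefficients by $\sigma$. For each $n$ we obtain a presentation of $V$ over $U$, with generators $\sigma(\alpha_n(\mathbf v))$ and the remaining $t_y$. It records the signs with which the generators act on $N^*$, and the values of the relators in $N^*$. By (A3), these values are powers of $h$ with standard exponents bounded independently of $n$. So infinitely many $n$ give the same presentation. Let $n_0$ be one of them and put $\mathbf u=\sigma(\alpha_{n_0}(\mathbf v))$. For the others, $\mathbf u\mapsto\sigma(\alpha_n(\mathbf v))$ defines the required automorphisms.
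\end{proof}

\subsection{Approximation over a full subgroup}
Call a convex subgroup $U$ \emph{full} if every periodic line and every surface tree lies in a translate of $Uo$. Throughout this subsection $U$ is full.

For a finite alphabet $\mathcal E$ put $L=\langle U,\mathcal E\mid [e,N^*]=1\ (e\in\mathcal E)\rangle$, so that $\bar L=\bar U*F(\mathcal E)$. Suppose $\pi\colon L\to H$ is a homomorphism that is the identity on $U$. Form an $L$-tree $\mathcal S$ from copies of $Uo$, by joining $lo$ to $leo$ with an \emph{edge} of length $\|\pi(e)\|$ for all $l\in L$ and $e\in\mathcal E$. Edges have stabiliser $N^*$. There is a $\pi$-equivariant $1$-Lipschitz map $f\colon\mathcal S\to T$, isometric on edges and on copies of $Uo$. Put $\lambda(l)=d_{\mathcal S}(o,lo)$.

\begin{lem}\label{free}
Let $F\subset H$ be finite and symmetric with $1\in F$, and let $\eps>0$. There are $\mathcal E$ and $\pi$ as above, with $0<\|\pi(e)\|<\eps$ for all $e$, and elements $\tilde g\in L$ for $g\in F$, such that:
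\begin{enumerate}
\item $\pi(\tilde g)=g$ and $\lambda(\tilde g)\le\|g\|+\eps$;
\item $\tilde g=g$ if $g\in U$;
\item $\widetilde{gg'}=\tilde g\tilde g'$ if $g,g',gg'\in F$.
\end{enumerate}
\end{lem}

\begin{proof}
We may work modulo $N^*$ and ignore the bounds on $\|\pi(e)\|$. Indeed, letters of length zero can be replaced by elements of $K$, and long letters can be subdivided. A letter whose image inverts $N^*$ can be corrected by an element of $K$. Finally, $\pi$ is injective on $N^*$, so the condition $\pi(\tilde g)=g$ determines the lifts from $\bar L$ to $L$, and these satisfy (2) and (3).

A \emph{lifting} over a set $Z\subseteq T$ is a function $c(x,x')\in\bar L$, defined for $x,x'\in\bar H$ with $xo,x'o\in Z$, such that
\[
c(x,x')c(x',x'')=c(x,x''),\qquad \pi c(x,x')=x^{-1}x',
\]
and $c(x,x')=x^{-1}x'\in\bar K$ when $xo=x'o$. Its \emph{excess} at a pair is $\lambda(c(x,x'))-d(xo,x'o)$. We build liftings piece by piece, adding letters as needed.

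Cut the convex hull of $Fo$ at its branch points and at $Fo$. The elements of $F$ restrict to partial isometries of the resulting intervals. Subdivide as in Theorem~\ref{imanishi}, and fix a class. Form a graph on its intervals, with an edge labelled $g\in F$ from $J$ to $J'$ whenever $gJ\cap J'$ is an arc. Choose $a_J\in\bar H$ with $a_J=a_{J'}g$ along a spanning tree. Let $Q$ be generated by the elements $a_{J'}ga_J^{-1}$ for all edges. Then $Y=Q\cdot\bigcup_Ja_JJ$ is a subtree. Let $Z\subset Y$ be the union of the $Q$-orbits of the endpoints of all the arcs $a_J(J\cap g^{-1}J')$. We construct a $Q$-invariant lifting over $Z$, with arbitrarily small excess at any prescribed finite set of pairs.

\textbf{Case 1:} $Y$ lies in a translate of $Uo$. Put $c(x,x')=x^{-1}x'\in\bar U$.

\textbf{Case 2:} the class is finite and Case 1 fails. Then $Y$ is an arc fixed by $Q$. It is not periodic, since $U$ is full, so $Q=1$. The set $Z$ consists of its two endpoints, and we join them by a new letter.

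\textbf{Case 3:} the class is minimal and Case 1 fails. The action on $Y$ is mixing, so it is minimal with dense orbits. Also $Y$ contains no $U$-arc, since otherwise mixing would put us in Case 1. Hence $Y$ contains no periodic arc and no surface tree, and its arc stabilisers are trivial. No subgroup has an axial action in $Y$ either. Such a subgroup would have non-trivial elements moving a fixed arc arbitrarily little. By saturation an element of $H\setminus N^*$ would fix that arc, making it periodic.

Take the Grushko decomposition of $Q$ relative to the stabilisers of the points of $Z$. By Theorem~\ref{rips}, every factor other than the free part is elliptic. For each of the finitely many orbits in $Z$ with trivial stabiliser, add to $Q$ a free factor $\Z$ fixing one point of that orbit. We get a group $Q^+$ acting on a tree $Y^+$ made of copies of $Y$, with dense orbits and trivial arc stabilisers. Killing the new factors gives an equivariant $1$-Lipschitz map $Y^+\to Y$.

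Apply Theorem~\ref{horbez} to $Y^+$, obtaining trees $R_n$ and maps $\phi_n\colon R_n\to Y^+\to Y$. Each $z\in Z$ now has a non-trivial stabiliser. This fixes a unique vertex $v_z$ of $R_n$, and $\phi_n(v_z)=z$. When arc stabilisers are trivial, the distance between the fixed points of two non-trivial elliptic elements is half the translation length of their product. Hence $d(v_z,v_{z'})\to d(z,z')$.

Fix a large $n$. The group $Q^+$ acts on the pairs $(v,x)$, where $v$ is a vertex of $R_n$, $x\in \bar H$ and $xo=\phi_n(v)$. For each of the finitely many orbits of edges, choose pairs $(v,x),(v',x')$ at the ends of a representative, and a new letter $e$ with $\pi(e)=x^{-1}x'$. Label all translates of the step from $(v,x)$ to $(v',x')$ by $e$. Label any step from a pair $(v,x)$ to a pair $(v,x'')$ by $x^{-1}x''\in\bar K$. Since $R_n$ is a tree with trivial edge stabilisers, the product of the labels along a path depends only on its ends. Restricting to the vertices $v_z$ gives the required lifting.

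\smallskip
Transport these liftings to the intervals $J$ by $a_J^{-1}$, and concatenate them along the convex hull of $Fo$. Invariance under the groups $Q$ gives $c(gx,gx')=c(x,x')$ when $xo,x'o$ are the ends of an arc $J\cap g^{-1}J'$. If $g,g',gg'\in F$, then $[o,g'o]$ is a concatenation of such arcs, so $c(g,gg')=c(1,g')$. Thus $\tilde g=c(1,g)$ satisfies (3). It satisfies (1) if the excesses are small enough. If $g\in U$, then all intervals in $[o,go]$ belong to Case 1, giving (2).
\end{proof}

Next we replace the edges by paths in $Uo$ that can be recognised. With the data of Lemma~\ref{free}, let $\Delta\subset\mathcal S$ be the convex hull of the points $\tilde go$. Let $\Delta^+$ be the union of $\Delta$ and all its translates that share an edge with it. Edge stabilisers act trivially, so $\Delta^+$ is a finite tree.

\begin{lem}\label{label}
There are a retraction $\rho\colon L\to U$ and a $\rho$-equivariant map $r\colon\mathcal S\to T$, with $r(o)=o$, such that:
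\begin{enumerate}
\item $r$ is isometric on $\Delta^+$;
\item if $g\in H$ and $g\,r(\mathsf e)\subseteq r(\Delta)$ for an edge $\mathsf e\subseteq\Delta$, then $g=\rho(l)$ for some $l\in L$ with $l\mathsf e\subseteq\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
We first forbid countably many orbits of periodic lines. Apart from its edges, $\Delta^+$ consists of finitely many copies of arcs of $Uo$. Forbid the orbits of the lines that share an arc with one of these. By Lemma~\ref{cone}(1) there are countably many. Next, consider two distinct edges of $\Delta^+$ that differ by an element fixing a common endpoint. This element is conjugate to some $b\in K\setminus N^*$. If $b$ fixes an arc of $T$, forbid the orbit of the line given by Lemma~\ref{cone}(2).

By Lemma~\ref{cone}(4), we can choose three periodic lines through $o$ for each letter $e$, so that all the chosen lines lie in distinct orbits, none forbidden. Put $\rho(e)=t_1t_2t_3$, where $t_i$ lies in the group $D$ of the $i$th line and $\|t_i\|=\|\pi(e)\|/3$. These elements centralise $N^*$, and they lie in $U$ because $U$ is full. Let $r$ be the inclusion on $Uo$, and let it send the edge of $e$ along the corresponding three periodic arcs. Our choices ensure that distinct germs at a point of $\Delta^+$ have distinct images. This proves (1).

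For (2), let $\mathsf e$ have letter $e$. Consider the point of $r(\mathsf e)$ where its first and second thirds meet. In $r(\Delta)$, germs belonging to these two orbits of lines meet only at the corresponding points of edges $l\mathsf e\subseteq\Delta$. So for one such $l$, the element $\rho(l)^{-1}g$ fixes a short arc around that point. This arc is not periodic, so $\rho(l)^{-1}g\in N^*$. Absorb this element into $l$.
\end{proof}

\begin{proposition}\label{exchange}
There is an $\aleph_1$-saturated ultrapower $\hat\fM$ of $\fM$ with the following property, where hats denote the objects of $\hat\fM$ at the same scale $s$. The convex subgroup $\langle H,\hat K\rangle$ has an isomorphism onto a convex subgroup of $\hat H$ which fixes $U$ and $\hat K$ pointwise and maps $H$ into the ultrapower of $U$.
\end{proposition}

\begin{proof}
Apply Lemmas~\ref{free} and~\ref{label} to every pair $i=(F,\eps)$. Let $\omega$ be an ultrafilter on these pairs along which $F$ exhausts $H$ and $\eps\to0$. It is countably incomplete, so $\hat\fM=\fM^\omega$ is $\aleph_1$-saturated. Call a family of real numbers \emph{negligible} if it tends to $0$ along $\omega$.

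The formula $j(g)=[\rho_i(\tilde g)]$ defines a homomorphism $j\colon H\to\hat H$. It fixes $U$ pointwise, preserves $\|\cdot\|$, and takes values in the ultrapower of $U$. Both $Ho$ and $j(H)o$ are isometric copies of $T$. So $\langle H,\hat K\rangle$ and $\langle j(H),\hat K\rangle$ are convex. We show that $j$ and the identity of $\hat K$ extend to an isomorphism between them.

\textbf{Step 1.} \emph{If $x,y\in H$, $k\in\hat K$, $kx\in y\hat K$ and $[o,xo]$ is a non-periodic arc, then $k\in\hat NK$.}

The countably many conditions $|u|\le s/n$ and $|y^{-1}ux|\le s/n$ are satisfied by $k$. By saturation they are satisfied by some $k_0\in K$. If $k\notin \hat Nk_0$, they also have a solution $k_1\in K\setminus N^*k_0$. Then $k_0^{-1}k_1$ fixes $[o,xo]$, contrary to Lemma~\ref{cone}(2).

\textbf{Step 2.} \emph{For $x,y\in H$ and $k,k'\in\hat K$,}
\begin{equation}\label{match}
kx=yk'\iff k\,j(x)=j(y)\,k'.
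\end{equation}

This is trivial if $x,y\in U$. It also holds if $k\in\hat NK$. Indeed, $j$ is a length-preserving homomorphism fixing $K\ni h$, so $g$ and $j(g)$ always act on $\hat N$ by the same sign. By symmetry assume $x\notin U$, so that $[o,xo]$ is a non-periodic arc. It suffices to show that each equation forces $k\in\hat NK$. For the left equation this is Step 1. Assume the right equation.

Suppose first that all arcs in the interiors of $[o,xo]$ and $[o,yo]$ are $U$-arcs. By Lemma~\ref{cone}(1), some arc $[x_1o,x_2o]$ in the interior of $[o,xo]$ is not periodic. Let $[y_1o,y_2o]$ be the arc in the same position in $[o,yo]$. Then $k_1=j(y_1)^{-1}kj(x_1)$ lies in $\hat K$. As $j$ fixes $U$, we have $k_1x_1^{-1}x_2\in y_1^{-1}y_2\hat K$. By Step 1, $k_1\in\hat NK$. Hence $k\in\hat Nj(H)\cap\hat K=\hat NK$.

Otherwise, by symmetry, some arc $I$ in the interior of $[o,xo]$ is not a $U$-arc. Let $\eta>0$ be its distance from $\{o,xo\}$. Write $k=[k_i]$. The following statements hold for $\omega$-almost all $i$.

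Put $\gamma=[o,\tilde xo]$ and $\gamma'=[o,\tilde yo]$ in $\mathcal S$. Choose points of $\gamma$ that $f$ sends to the ends of $I$. The segment between them does not lie in one copy of $Uo$. So $\gamma$ contains an edge $\mathsf e$ at distance at least $\eta-\eps$ from its ends. The element $k_i$ moves the ends of $r(\gamma)$ negligibly close to those of $r(\gamma')$. Since $T$ is a tree, $k_ir(\mathsf e)\subseteq r(\gamma')$. Lemma~\ref{label} gives $k_i=\rho_i(l_i)$ with $l_i\gamma\cup\gamma'\subseteq\Delta^+$. As $r$ is isometric there, $l_i$ moves the ends of $\gamma$ negligibly close to those of $\gamma'$.

Applying $f$, we see that $[\pi_i(l_i)]$ satisfies the hypotheses of Step 1. So there is a fixed $k_0\in K$ with $\pi_i(l_i)\in k_0N^*$ and $k_0x\in yK$. By Lemma~\ref{free}(2) and (3), $k_0\gamma=\gamma'$. Therefore $m_i=k_0^{-1}l_i$ shifts $\gamma$ along itself by a negligible amount, apart from negligible end pieces. Moreover $f\circ m_i=f$. If the shift were non-zero, then $f(\gamma)$ would have negligible diameter, whereas it contains $I$. So $m_i$ fixes $\mathsf e$, and $m_i\in N^*$. Hence $k_i=\rho_i(l_i)\in k_0N^*$. This proves \eqref{match}.

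\textbf{Step 3.} A word $k_0g_1k_1\cdots g_nk_n$, with $k_a\in\hat K$ and $g_a\in H$, has two values: one using the $g_a$, and one using the $j(g_a)$. We must show that one is trivial exactly when the other is. Each value comes with a piecewise geodesic path in $\hat T$. By \eqref{match}, the two paths backtrack by the same amount at each $k_a$.

Absorb any $g_a\in K$ into its neighbours. If there is backtracking at $k_a$, write $g_a=g_a'y^{-1}$ and $g_{a+1}=xg_{a+1}'$, where $k_ax=yk'$ and $[o,yo]$ is the whole overlap. Replace $g_ak_ag_{a+1}$ by $g_a'k'g_{a+1}'$. These moves preserve both values. Each leads to a smaller $n$, or keeps $n$ and reduces the number of places with backtracking. So we end either with $n=0$, when the two values agree, or with two non-degenerate geodesics, when both values are non-trivial.
\end{proof}

\subsection{Convex subgroups are elementary}
Formulas in this subsection are in the language of $\fR[G]$ and may have parameters in $\fR^*$. Witnesses in the sorts of $\fR^*$ can be treated as further parameters. Since $S^*\subseteq K$, a group isomorphism fixing $K$ pointwise is an isomorphism of structures over $\fR^*$.

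\begin{proposition}\label{elementary}
In every $\aleph_1$-saturated model of $\mathsf T$ we have $\fR^*[U]\preceq\fR^*[G^*]$ for all convex $U$, at all scales. Also $\fR^*[G_0]\preceq\fR^*[G^*]$.
\end{proposition}

\begin{proof}
We prove by induction on $k$, for all models and scales at once, that $\Sigma_k$ and $\Pi_k$ formulas over a convex $U$ have the same truth value in $\fR^*[U]$ as in $\fR^*[G^*]$. This is clear for $k=0$. Assume it for $k$. By a witness we mean a tuple satisfying the formula in $\fR^*[G^*]$. We first show:
\begin{itemize}
\item[$(*)$] a $\Pi_k$ formula $\theta(\mathbf y)$ over a convex $U$ that has a witness in $H$ has a witness in $U$.
\end{itemize}
By Zorn's lemma there is a maximal convex $U_1\supseteq U$ such that every $\Pi_k$ formula over $U$ with a witness in $U_1$ has one in $U$.

Suppose that $U_1$ is not full. By mixing, some periodic line or surface tree contains no $U_1$-arc. Translate it to pass through $o$, and form $V\supsetneq U_1$ as in Lemma~\ref{shrink}. Let a $\Pi_k$ formula $\psi$ over $U_1$ have a witness $\mathbf w(\mathbf u)$ in $V$. Here $\mathbf w$ is a tuple of words over $U_1$, and $\mathbf u$ is given by that lemma. By the induction hypothesis for $V$, every $\mathbf w(\beta_n(\mathbf u))$ is a witness. Use the least number principle to choose $\mathbf u'$ of minimal length such that $\mathbf w(\mathbf u')$ is a witness. Then $\|\mathbf u'\|=0$, so this witness lies in $U_1$. This contradicts maximality.

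So $U_1$ is full. Let $\Phi$ be the isomorphism given by Proposition~\ref{exchange} for $U_1$, and let $\mathbf y$ in $H$ be a witness of $\theta$. It is also a witness in $\hat\fM$. Apply the induction hypothesis in $\hat\fM$ to the domain and image of $\Phi$. This shows that $\Phi(\mathbf y)$ is a witness. By \L o\'s's theorem $\theta$ has a witness in $U_1$, and hence in $U$. This proves $(*)$.

Now let a $\Pi_k$ formula over $U$ have a witness in $G^*$, and take one of minimal length $s'$. If it is not in $H$, then $s\ll s'$. So $U$ lies in the point stabiliser $K'$ at scale $s'$. The subgroup $K'$ is convex at that scale, so $(*)$ gives a witness in $K'$. That witness is shorter, which is impossible. Thus there is a witness in $H$, and by $(*)$ there is one in $U$. Together with the induction hypothesis, this proves the statement for $k+1$.

In particular $(*)$ holds for all formulas. The same minimality argument shows that a satisfiable formula over $G_0$ has a witness of standard length. The Tarski--Vaught test completes the proof.
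\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Take two models of $\mathsf T$. Their reducts to the language of $\fR$ are elementarily equivalent. By the Keisler--Shelah theorem, we may pass to $\aleph_1$-saturated ultrapowers in which these reducts are isomorphic. The group $G_0$ is generated by $S^*$, and the formulas $W_n$ give all its relations. Hence the two structures $\fR^*[G_0]$ are isomorphic. By Proposition~\ref{elementary}, the two models agree on every sentence of the language of $\fR[G]$.

By the completeness theorem, $\mathsf T$ proves or refutes each such sentence. Since $\mathsf T$ is true and recursively enumerable, a search through proofs decides the theory of $\fR[G]$.
\end{proof}

\section{Seifert 3-manifold groups with negative characteristic and proof of Theorem A}

Put $\fR_0=(\Z,+,1)$. Its theory is decidable. Finitely generated virtually abelian groups, and homomorphisms between them, are definable in $\fR_0$. We state the next proposition with peripheral subgroups, for use in Section~\ref{other}.

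\begin{proposition}\label{pieces}
Let $P_1,\dots,P_m\cong\Z^2$, with $m\ge0$, be subgroups of a finitely generated group $G$. Suppose that one of the following holds.
\begin{enumerate}
\item $G$ has a normal subgroup $N\cong\Z$ such that $\Gamma=G/N$ is a non-elementary convex cocompact group of isometries of $\mathbb H^2$. The $P_i$ are the preimages of the groups of distinct boundary circles of its convex core.
\item $G$ is torsion-free, non-abelian and hyperbolic relative to the $P_i$, and $N=1$.
\end{enumerate}
Let $S$ be the union of $N$, the $P_i$ and a finite symmetric generating set. Then $(G,N,S)$ is admissible, and the natural coordinates on $S$ give a coding over $\fR_0$.
\end{proposition}

\begin{proof}
In both cases $\Gamma$ is hyperbolic relative to the proper subgroups $P_i/N$ and is not virtually cyclic. So (A1) follows from \cite[Proposition 5.2]{Os2}. In case (2) there is nothing to check for (A2) and (A3).

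In case (1) there are finitely many conjugacy classes of elements $g\ne1$ of finite order in $\Gamma$. Each is a rotation or a reflection. Its fixed set in the convex hull of the limit set is compact or is the axis of an element of $\Gamma$. For $x$ in that hull, the geodesic $[x,gx]$ passes uniformly close to this fixed set. Such geodesics project to paths uniformly close to geodesics of $X$. This gives (A2).

For (A3), let $a$ be an integral cocycle of the extension, with $\Gamma$ acting by signs. As $\Gamma$ is hyperbolic, Mineyev's theorem \cite{Mi} gives a real cochain $u$ with $a-\delta u$ bounded. Then $a-\delta\lfloor u\rfloor$ is a bounded integral cocycle in the class of $a$.

We construct $W_n$ recursively. Suppose a relation of length $n$ has two letters $s,s'\in P_i$ separated by a subword $w$ that represents some $p\in P_i$. It then follows from two shorter relations: $wp^{-1}=1$, and the relation obtained by replacing $sws'$ by the single letter $sps'$. This possibility is expressed using the earlier formulas and a quantifier over $p$.

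If there is no such pair, every peripheral letter is an isolated component of a cycle in $X$. By \cite[Lemma 2.27]{Os1} and the linear relative isoperimetric inequality, its image in $P_i/N$ has word length at most a fixed multiple of $n$. So modulo $N$ there is a computable finite list of possible words. For each, the word problem in $G$ reduces the relation to a linear equation in the exponents of $h$, or shows it to be impossible. Let $W_n$ be the disjunction of all these possibilities.
\end{proof}

\begin{proof}[Proof of Theorem A]
\textbf{Case 1:} $\chi(B)<0$. Apply Proposition~\ref{pieces}(1) with $m=0$, and then Theorem~\ref{reduction}. The first-order theory of $G$ is decidable, and so is its Diophantine problem.

\textbf{Case 2:} $\chi(B)\ge0$ and $M$ is not a closed Nil manifold. Then $G$ is virtually abelian, hence definable in $\fR_0$, and both problems are decidable.

\textbf{Case 3:} $M$ is a closed Nil manifold. By \cite[Theorem A]{GL} the Diophantine problem is undecidable, and so is the first-order theory.
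\end{proof}

Case 1 used only the hypotheses of Proposition~\ref{pieces}(1). So it applies directly to $BS(k,\pm k)$ for $k\ge2$, where $\Gamma=\Z/k*\Z$.

\section{Other 3-manifold groups}\label{other}

\subsection{Orientable manifolds}

\begin{proposition}\label{graph}
Let $G$ be the fundamental group of a finite graph of groups whose vertex groups and edge monomorphisms are $\emptyset$-definable in a structure $\fR$ with decidable theory. Suppose that the action on the Bass--Serre tree is non-elementary, and that the paths fixed by non-trivial elements have bounded length. Then $G$ has a coding over $\fR$ for which $\fR[G]$ has decidable theory.
\end{proposition}

\begin{proof}
Let $N=1$, and let $S$ consist of the vertex groups, the stable letters and their inverses. Then $X$ is equivariantly quasi-isometric to the Bass--Serre tree, which gives (A1). Fixed subtrees of non-trivial elements have bounded diameter, which gives (A2).

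A word of length $n$ in $S$ can be rewritten as a loop in the graph of groups with $O(n)$ edges. A loop with no edges is tested in a vertex group. By the normal form theorem, any other loop is trivial exactly when it has a backtrack through an edge group whose removal leaves a trivial loop. This defines $W_n$ recursively, and Theorem~\ref{reduction} applies.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $G=\pi_1(M)$. Suppose first that $G=G_1*G_2$, where $G_1$ is the group of a closed Nil or Sol manifold. Take $a\ne1$ in an abelian normal subgroup of $G_1$. Then
\begin{equation}\label{factor}
G_1=\{g\in G:[gag^{-1},a]=1\}.
\end{equation}
The group $G_1$ is virtually polycyclic and not virtually abelian, so its theory is undecidable \cite{Ro}. By \eqref{factor}, so is that of $G$.

Now suppose there is no such summand. We use the prime decomposition, the loop theorem, the torus decomposition and geometrisation; see \cite[Chapter 1]{AFWbook}. We do not cut further any irreducible piece with virtually abelian group. This expresses $G$ as a finite graph of groups with edge groups trivial or $\Z^2$. Each vertex group is virtually abelian, or is the group of a Seifert piece with $\chi(B)<0$, or is the group of a geometrically finite hyperbolic piece. In the last two cases Proposition~\ref{pieces} applies, with the $P_i$ the groups of the boundary tori.

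Starting from $\fR_0$, adjoin these vertex groups one at a time using Theorem~\ref{reduction}. We obtain a structure $\fR$ with decidable theory in which all vertex groups are definable. The edge monomorphisms are definable too, since the maps $\Z^2\to P_i$ are part of the codings.

No non-trivial element fixes a path of five edges in the Bass--Serre tree; compare \cite[Lemma 2.4]{WZ}. Indeed, all edges of a fixed path are tori. No interior vertex is hyperbolic, because the peripheral subgroups there form a malnormal family. So each interior vertex is a Seifert piece with $\chi(B)<0$ or a twisted $I$-bundle over the Klein bottle. At a vertex of the first kind the element is a power of the fibre. By minimality of the torus decomposition, two interior vertices of the first kind can be neither adjacent nor separated by a single $I$-bundle. Two $I$-bundles are not adjacent, since their union would be a flat, Nil or Sol manifold. So there are at most three interior vertices.

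If the action is elementary, then $G$ is a vertex group or is virtually cyclic, and we are done. Otherwise Proposition~\ref{graph} applies.
\end{proof}

\subsection{Remaining questions}
The definition \eqref{factor} is an equation. So by \cite[Theorem A]{GL}, a Nil summand makes the Diophantine problem undecidable. For orientable manifolds without Sol summands, the Diophantine problem is therefore decidable exactly when the first-order theory is. We have not settled the Sol case, which was raised in \cite{GL}.

\begin{qu}
Is the Diophantine problem decidable in the group of a closed Sol manifold?
\end{qu}

We have also not treated non-orientable manifolds that are not Seifert fibered. Our argument gives an algorithm for each fixed group, and no bound on its running time.

\begin{thebibliography}{99}
\bibitem{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{Decision problems for 3-manifolds and their fundamental groups}, Geom. Topol. Monogr. 19 (2015).
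\bibitem{AFWbook} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, European Mathematical Society, 2015.
\bibitem{BF} M. Bestvina and K. Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002).
\bibitem{Bo} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).
\bibitem{CK} C. C. Chang and H. J. Keisler, \emph{Model theory}, 3rd ed., North-Holland, 1990.
\bibitem{CHR} L. Ciobanu, D. Holt and S. Rees, \emph{Equations in groups that are virtually direct products}, J. Algebra 545 (2020).
\bibitem{Da} F. Dahmani, \emph{Existential questions in (relatively) hyperbolic groups}, Israel J. Math. 173 (2009).
\bibitem{DG} F. Dahmani and V. Guirardel, \emph{Foliations for solving equations in groups: free, virtually free, and hyperbolic groups}, J. Topol. 3 (2010).
\bibitem{GLP} D. Gaboriau, G. Levitt and F. Paulin, \emph{Pseudogroups of isometries of $\R$ and Rips' theorem on free actions on $\R$-trees}, Israel J. Math. 87 (1994).
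\bibitem{GL} R. D. Gray and A. Levine, \emph{Decidability of equations and first-order theory in Seifert 3-manifold groups}, arXiv:2512.07690.
\bibitem{Gu} V. Guirardel, \emph{Actions of finitely generated groups on $\R$-trees}, Ann. Inst. Fourier 58 (2008).
\bibitem{Ho} C. Horbez, \emph{The boundary of the outer space of a free product}, Israel J. Math. 221 (2017).
\bibitem{KM1} O. Kharlampovich and A. Myasnikov, \emph{Elementary theory of free non-abelian groups}, J. Algebra 302 (2006).
\bibitem{KM2} O. Kharlampovich and A. Myasnikov, \emph{Decidability of the elementary theory of a torsion-free hyperbolic group}, arXiv:1303.0760.
\bibitem{KM3} O. Kharlampovich and A. Miasnikov, \emph{Model theory and algorithms for one-relator groups}, arXiv:2610.25305.
\bibitem{Li} H. Liang, \emph{Equation problem over central extensions of hyperbolic groups}, J. Topol. Anal. 6 (2014).
\bibitem{Me} Yu. I. Merzlyakov, \emph{Positive formulae on free groups}, Algebra i Logika 5 (1966).
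\bibitem{MN} A. Miasnikov and A. Nikolaev, \emph{Nonstandard free groups}, arXiv:2602.02933.
\bibitem{Mi} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).
\bibitem{Os1} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{Os2} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{RW} C. Reinfeldt and R. Weidmann, \emph{Makanin--Razborov diagrams for hyperbolic groups}, Ann. Math. Blaise Pascal 26 (2019).
\bibitem{RS} E. Rips and Z. Sela, \emph{Structure and rigidity in hyperbolic groups I}, Geom. Funct. Anal. 4 (1994).
\bibitem{Ro} N. S. Romanovski\u{\i}, \emph{On the elementary theory of an almost polycyclic group}, Math. USSR-Sb. 39 (1981).
\bibitem{Sc} P. Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983).
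\bibitem{Se} Z. Sela, \emph{Diophantine geometry over groups VI} and \emph{VII}, Geom. Funct. Anal. 16 (2006) and Proc. London Math. Soc. 99 (2009).
\bibitem{WZ} H. Wilton and P. Zalesskii, \emph{Profinite properties of graph manifolds}, Geom. Dedicata 147 (2010).
\end{thebibliography}

\end{document}
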